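\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{paulin}{Paulin's Theorem}
\newtheorem*{swarup}{Swarup's Question}
\newtheorem*{ML1}{Main Lemma~I}
\newtheorem*{ML2}{Main Lemma~II}
\theoremstyle{definition}
\newtheorem*{defin*}{Definition}
\theoremstyle{remark}
\newtheorem*{example*}{Example}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\HH}{\mathcal H}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\begin{document}

\title{On non-positively curved Kazhdan groups\\ with infinitely many outer automorphisms}
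\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We construct a finite non-positively curved $2$-complex whose
fundamental group has Kazhdan's property~(T) and an infinite outer
automorphism group. Thus Swarup's question on Dehn twists in CAT(0)
groups has a negative answer even up to subgroups of finite index. In
higher dimensions we realise subgroups of finite index in $\GL_n(\Z)$
by outer automorphisms of such groups.
\end{abstract}

\section{Introduction}
Let $G$ be a {\it CAT(0) group}, that is a group acting properly and
co-compactly by isometries on a locally compact Hadamard space $X$. A
finite list $a=(a_i)$ of its elements determines the convex function
\begin{equation}
\label{length}
L_a(y)=\sum_i d(a_i\cdot y,y),\qquad y\in X.
\end{equation}
Suppose that the list generates $G$. For an automorphism $\varphi$ the
minimum of $L_{\varphi(a)}$ depends on the outer class of $\varphi$
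only, and $\Out(G)$ is infinite precisely when these minima are
unbounded. In negative curvature one can rescale $X$ by the minima and
pass to a limit, which gives the following result~\cite{Pau}.

\begin{paulin}
A word hyperbolic group with an infinite outer automorphism group acts
on an $\R$-tree without a global fixed point. In particular, $\Out(G)$
is finite for every hyperbolic group $G$ with property~{\rm(T)}.
\end{paulin}

Rips and Sela~\cite{RS} went on to show that for a one-ended
torsion-free hyperbolic group a subgroup of finite index in $\Out(G)$
is generated by {\it Dehn twists}. These are the automorphisms which
come from splittings of $G$ as an amalgam or an HNN extension. The
corresponding problem in non-positive curvature is Question~2.1 in
Bestvina's list~\cite{Bes}.

\begin{swarup}
Let $G$ be a CAT(0) group. Is $\Out(G)$ virtually generated by Dehn
twists? In particular, if $\Out(G)$ is infinite, does $G$ have a Dehn
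twist of infinite order?
\end{swarup}

Taken literally, the question has negative answers caused by abelian
subgroups. For instance, if $\zeta$ is a primitive fifth root of unity,
the crystallographic group $\Z[\zeta]\rtimes\Z/5$ does not split,
although the units of $\Z[\zeta]$ give infinitely many outer
automorphisms. Fioravanti~\cite{Fio} has recently found special groups
for which Dehn twists do not suffice. In both cases the phenomenon
disappears in a subgroup of finite index; he proves that this is so
for all special groups. Splittings are also known to
exist for toral groups with isolated flats and infinite
$\Out$~\cite{Gro}. To our knowledge, it has remained open whether a
CAT(0) group with infinite $\Out$ must virtually split, and even
whether it can have property~(T).

Without a curvature hypothesis, Paulin's question on the existence of
Kazhdan groups with infinite $\Out$ was answered by Ollivier and
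Wise~\cite{OW} and by de Cornulier~\cite{Cor}. The former use kernels
in a Rips construction, which are not finitely presented. The latter
uses groups such as $\SL_3(\Z)\ltimes\Z^{3m}$, which have distorted
cyclic subgroups. Neither kind is CAT(0).

In this note we show that Kazhdan CAT(0) groups with infinite $\Out$
exist, already in dimension two. We take some terminology and a width
inequality from Kokarev's work
on conjugacies of finite lists~\cite{Kok}. He studies a list through
the moduli space of its length minimising equivariant maps. This space
is convex and is compact modulo the centraliser of the list, and the
length grows linearly away from it. We prescribe such moduli spaces
instead of deriving them from a given group. Our groups are generated
by a few finite subgroups whose moduli spaces cut one flat along
transverse affine subspaces. Translations along these subspaces
centralise the corresponding subgroups. Thus the subspaces can be moved
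so that any two subgroups stay simultaneously conjugate to their
images, while the whole list does not. Convexity and compactness of
moduli spaces show that the resulting automorphisms are outer, also on
subgroups of finite index.

\section{Statements and discussion of results}
\subsection{Two-dimensional complexes}
By a {\it non-positively curved complex} we mean a connected piecewise
Euclidean complex whose universal cover is an Hadamard space. If the
complex is finite, then its fundamental group is a torsion-free CAT(0)
group.

\begin{theorem}
\label{t1}
There exists a finite non-positively curved complex of dimension two
whose fundamental group $K$ has property~{\rm(T)} and is such that
$\Out(K')$ contains an element of infinite order for every subgroup
$K'\leqslant K$ of finite index.
\end{theorem}

Property~(T) passes to subgroups of finite index and forces a fixed
point in every action on a tree or an $\R$-tree;
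see~\cite[Sect.~1.7 and~2.3]{BHV}. Hence no subgroup of finite index in
$K$ splits or has a non-trivial Dehn twist. Both parts of Swarup's
Question therefore fail for all these subgroups, and Paulin's Theorem
does not extend to CAT(0) groups. The dimension is the smallest
possible, since a non-trivial free group does not have property~(T).

\subsection{Arithmetic groups of outer automorphisms}
In higher dimensions the outer automorphism group can be far from
abelian.

\begin{theorem}
\label{t2}
For every $n\geqslant 1$ there exists a finite non-positively curved
complex whose fundamental group $K$ has property~{\rm(T)} and is such
that, for every subgroup $K'\leqslant K$ of finite index, $\Out(K')$
contains a copy of a subgroup of finite index in $\GL_n(\Z)$.
\end{theorem}

\begin{example*}
A right-angled Artin group embeds in $\GL_n(\Z)$ for some
$n$~\cite{DaJ}. Powers of its standard generators generate an
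isomorphic group, and suitable powers lie in any given subgroup of
finite index. Thus every right-angled Artin group embeds in the outer
automorphism group of a torsion-free Kazhdan CAT(0) group.
\end{example*}

Both theorems come from one construction, which assigns a group to a
periodic arrangement of affine subspaces. It is described in
Sect.~\ref{arr}, and the two arrangements that we need are given in
Sect.~\ref{proofs}. Property~(T) is obtained from small angles between
finite subgroups, as for the generalised triangle groups
in~\cite{CCKW}. The additional point is that the rotations of a
crystallographic group are placed inside these finite subgroups. This
produces a periodic flat without destroying property~(T).

\section{Preliminaries}
\subsection{Moduli spaces of lists}
The function~\eqref{length} is the length of the equivariant map of a
tree which sends a base vertex to $y$ and edges to geodesics. We call
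the set of its minimisers the {\it moduli space} of the list. It is
closed, convex, and invariant under the centraliser of the list. For a
list generating a finite group it is the set of fixed points.

The following is a large-scale form of the width inequality
in~\cite{Kok}. We include the short proof.

\begin{prop}
\label{width}
Let $a=(a_i)$ be a finite list of isometries of a locally compact
Hadamard space $X$ with no common fixed point on the ideal boundary,
and let $y_0\in X$. Then there is a constant $C$ such that
$$
d(y_0,y)\leqslant C(L_a(y)+1)\quad\text{for all}\quad y\in X.
$$
In particular, the centraliser of the list in any group acting properly
on $X$ is finite.
\end{prop}
\begin{proof}
Otherwise there are points $y_j$ with $d(y_0,y_j)>j(L_a(y_j)+1)$. By
convexity, $L_a$ is at most $L_a(y_0)+t/j$ at the point of the segment
$[y_0,y_j]$ at distance $t$ from $y_0$. A subsequence of the segments
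converges to a ray on which $L_a$ is bounded. Its endpoint is fixed by
all the $a_i$, a contradiction. The centraliser preserves $L_a$, so its
orbits are bounded.
\end{proof}

\begin{lemma}
\label{restrict}
Let $G$ be a CAT(0) group with property~{\rm(T)}, and let
$\Phi\leqslant\Aut(G)$ be a torsion-free subgroup which contains no
non-trivial inner automorphisms. Then for every subgroup $K\leqslant G$
of finite index a subgroup of finite index in $\Phi$ embeds in
$\Out(K)$.
\end{lemma}
\begin{proof}
Let $K_0\leqslant K$ be a normal subgroup of finite index in $G$. It
fixes no point on the ideal boundary of $X$. Indeed, it has no
non-trivial homomorphisms to $\R$, so it would preserve the Busemann
function of such a point, and by co-compactness this function would be
bounded. By Prop.~\ref{width} the centraliser $Z$ of $K_0$ in $G$ is
finite.

If $\psi\in\Aut(G)$ is the identity on $K$, then $g$ and $\psi(g)$
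conjugate $K_0$ in the same way, and so $\psi(g)\in gZ$ for all
$g\in G$. Since $G$ is finitely generated, there are only finitely many
such $\psi$.

The stabiliser $\Phi_K$ of $K$ has finite index in $\Phi$. An element
of the kernel of $\Phi_K\to\Out(K)$ differs from one of these $\psi$ by
an inner automorphism of $G$. Since $\Phi$ embeds in $\Out(G)$, the
kernel is finite, and hence trivial.
\end{proof}

\subsection{Angles between finite subgroups}
For subgroups $H_1$ and $H_2$ of a group denote by
$\varepsilon(H_1,H_2)$ the supremum of $|\langle v_1,v_2\rangle|$, where
$v_i$ is an $H_i$-invariant vector of norm at most one in a unitary
representation of $\langle H_1,H_2\rangle$ without non-zero invariant
vectors. We use the following criterion of Ershov and
Jaikin-Zapirain~\cite[Th.~1.2]{EJ}, which goes back to Dymara and
Januszkiewicz~\cite{DJ}.

\begin{prop}
\label{T}
Let a group be generated by finite subgroups $H_1,\dots,H_k$, where
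$k\geqslant 2$, such that $\varepsilon(H_i,H_j)<1/(k-1)$ for all
$i\ne j$. Then it has property~{\rm(T)}.
\end{prop}

\begin{defin*}
Let $p$ be a prime. A {\it $p$-block} is a finite $p$-group $V$,
generated by two copies $E^-$ and $E^+$ of a non-trivial group $E$,
together with a central element $\rho$ of order $p$. We require a
homomorphism $r:V\to E\times E$ such that
$$
r(e^-)=(e,1),\qquad r(e^+)=(1,e),\qquad r(\rho)=1,
$$
where $e^\pm\in E^\pm$ are the copies of $e\in E$. We write
$\varepsilon(V)$ for $\varepsilon(E^-,E^+)$. The {\it girth} of the
block is the girth of the coset graph of $V/\langle\rho\rangle$ with
respect to the images of $E^-$ and $E^+$.
\end{defin*}

The edges of this graph are the elements of $V/\langle\rho\rangle$, and
its vertices are the cosets of the two subgroups. Thus the girth is the
least number $2m>0$ for which an alternating product of $2m$
non-trivial elements of $E^-$ and $E^+$ lies in $\langle\rho\rangle$.

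The first block that we need is related to Wenger's graphs~\cite{We};
see~\cite{CK} for a similar computation of angles.

\begin{lemma}
\label{block1}
There is a $2$-block $V$ of girth at least $8$ with
$\varepsilon(V)<1/3$.
\end{lemma}
\begin{proof}
Let $E$ be the additive group of the field $\F_q$, where $q=32$. Let
$P$ be the space of polynomials over $\F_q$ of degree at most $3$ in a
variable $t$. Set $V=P\rtimes\F_q$, where $s\in\F_q$ acts by
$t\mapsto t+s$. Let $E^-$ be the second factor, $E^+=\F_q\,t^3$, and let
$\rho$ be the constant polynomial~$1$. The polynomials
$$
(t+s)^3=t^3+st^2+s^2t+s^3,\qquad s\in\F_q,
$$
span $P$, so $E^\pm$ generate $V$. The map $r$ records the translation
and the coefficient of $t^3$.

Suppose that an alternating product of $2m\leqslant 6$ non-trivial
elements lies in $\langle\rho\rangle$. Its total translation is zero,
and its polynomial part is $\sum_{j=1}^m c_j(t+s_j)^3$, where
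$c_j\ne 0$ and the $s_j$ are the partial sums of the translations.
Cyclically consecutive $s_j$ are distinct. Hence $m$ equals $2$ or $3$,
and all the $s_j$ are distinct. Since the polynomial is constant, the
sums $\sum c_j$, $\sum c_js_j$, and $\sum c_js_j^2$ vanish. By the
Vandermonde determinant all $c_j$ are zero, a contradiction.

Now let $v$ be an $E^-$-invariant vector in a unitary representation of
$V$ without invariant vectors. The characters of $P$ have the form
$(-1)^{\Tr\lambda(\cdot)}$, where $\lambda$ is an $\F_q$-linear
functional. Write $v=\sum v_\lambda$ accordingly. The component $v_0$
is $V$-invariant and therefore zero, and $\norm{v_\lambda}$ is constant
on $E^-$-orbits of functionals. The projection of $v$ to the
$E^+$-invariant vectors has squared norm
$$
\sum_{\lambda(t^3)=0}\norm{v_\lambda}^2
=\sum_{\lambda\ne0}\frac{\#\{s:\lambda((t+s)^3)=0\}}{q}\norm{v_\lambda}^2
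\leqslant\frac3q\norm{v}^2,
$$
since $\lambda((t+s)^3)$ is a non-zero polynomial in $s$ of degree at
most $3$. Thus $\varepsilon(V)^2\leqslant 3/32<1/9$.
\end{proof}

The estimate of angles in the next lemma uses the tensor square
argument from~\cite{EJ,EJK}.

\begin{lemma}
\label{block2}
Let $\gamma$ and $\varepsilon$ be positive numbers. Then for every
sufficiently large prime $p$ there is a $p$-block $V$ of girth at least
$\gamma$ with $\varepsilon(V)<\varepsilon$.
\end{lemma}
\begin{proof}
Consider the quotient of the free associative $\F_p$-algebra on $u$ and
$v$ by $u^2$, $v^2$, and all monomials of length greater than $c$. Let
$V_c$ be the group generated by $E^-=1+\F_pu$ and $E^+=1+\F_pv$. It is
a $p$-group of nilpotency class at most $c$, and $V_1=\F_p\times\F_p$.
An alternating product of $j$ non-trivial elements, where
$1\leqslant j\leqslant c$, has a non-zero term of degree $j$, and so is
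non-trivial in $V_c$.

Fix an integer $b\geqslant\gamma$ and set $c=2^{b+2}$. In the free
product $E^-*E^+$ define $w_1=[1+u,1+v]$ and $w_{j+1}=[w_j,1+u]$. These
elements are non-trivial, because the centraliser of $1+u$ is $E^-$,
which meets the commutator subgroup trivially. The element $w_b$ has
fewer than $c$ syllables and is a commutator of weight $b+1$. Hence it
gives a non-trivial element in the kernel of $V_c\to V_b$. This kernel
is a normal subgroup of a $p$-group, and so contains a central element
$\rho$ of order $p$. Thus $V=V_c$ is a block of girth greater than $b$,
with $r$ the projection to $V_1$.

Let $\varepsilon_j$ be the supremum of $\varepsilon(H_1,H_2)$ over all
finite $p$-groups $\langle H_1,H_2\rangle$ of class at most $j$. It is
enough to consider non-trivial irreducible representations $\pi$. Those
of dimension one contribute zero, and in particular $\varepsilon_1=0$.
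Otherwise $\dim\pi\geqslant p$, and $\pi\otimes\bar\pi$ factors through
the quotient by the centre. For a unit vector $v_i$ the invariant
component of $v_i\otimes\bar v_i$ has norm $(\dim\pi)^{-1/2}$. If $v_i$
is $H_i$-invariant, we obtain
$$
|\langle v_1,v_2\rangle|^2
=\langle v_1\otimes\bar v_1,v_2\otimes\bar v_2\rangle
\leqslant 1/p+\varepsilon_{j-1}.
$$
Thus $\varepsilon_j^2\leqslant 1/p+\varepsilon_{j-1}$. Since $c$ does
not depend on $p$, we have $\varepsilon_c\to0$ as $p\to\infty$.
\end{proof}

\section{Groups of periodic arrangements}
\label{arr}
Let $\zeta$ be an orthogonal transformation of $\R^d$ of prime order
$p$ without non-zero fixed vectors. Let $A$ be a $\zeta$-invariant
lattice and $\Delta=A\rtimes\langle\zeta\rangle$. The stabiliser
$\Delta_z$ of a point $z\in\R^d$ is either trivial or generated by the
rotation $\sigma_z$ about $z$ with linear part $\zeta$. In the second
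case we call $z$ a {\it centre}. The centres form a discrete set.

Let $U_1,\dots,U_k$, where $k\geqslant2$, be pairwise complementary
$\zeta$-invariant subspaces of dimension $d/2$, each spanned by vectors
of $A$. Denote by $\theta$ the smallest angle between non-zero vectors
in two different $U_i$. Choose affine subspaces $\ell_i$ parallel to
$U_i$, and let $\HH$ be the union of their $\Delta$-orbits. This family
is locally finite. The members of the orbit of $\ell_i$ are said to
have {\it type} $i$. Two members of different types meet in exactly one
point, which we call a {\it crossing}.

\begin{defin*}
The arrangement $\HH$ is {\it admissible} if
\begin{itemize}
\item[(i)] no point lies on three of its members;\item[(ii)] $\Delta$ is generated by the stabilisers of the points
  $\ell_i\cap\ell_j$, where $i\ne j$.
\end{itemize}
\end{defin*}

Fix an admissible arrangement and a $p$-block $V$. Take a copy
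$E_\ell=\{e_\ell:e\in E\}$ of $E$ for every $\ell\in\HH$. We define $G$
as the quotient of the free product of $\Delta$ and all the $E_\ell$ by
the following relations.
\begin{itemize}
\item[(R1)] $\delta e_\ell\delta^{-1}=e_{\delta\ell}$ for all
  $\delta\in\Delta$, $\ell\in\HH$, and $e\in E$.
\item[(R2)] If the type of $\ell$ is smaller than the type of $m$, then
  $e^-\mapsto e_\ell$, $e^+\mapsto e_m$ extends to a homomorphism
  $V\to G$.
\item[(R3)] If in addition $z=\ell\cap m$ is a centre, then this
  homomorphism sends $\rho$ to $\sigma_z$.
\end{itemize}
For $z\in\R^d$ let $G_z$ be the subgroup of $G$ generated by $\Delta_z$
and the groups $E_\ell$ with $z\in\ell$. By~(R1) we have
$G_{\delta z}=\delta G_z\delta^{-1}$.

\begin{lemma}
\label{local}
The group $G_z$ is isomorphic to $\Delta_z$, to $E\times\Delta_z$, or to
$V$, according as $z$ lies on zero, one, or two members of $\HH$.
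Moreover, there is a homomorphism from $G$ to a finite group which is
injective on every $G_z$.
\end{lemma}
\begin{proof}
A rotation $\sigma_z$ preserves every member of $\HH$ through $z$. So
the relations show that $G_z$ is a quotient of the group in the
statement. It remains to map $G$ to a finite group in such a way that
these three kinds of groups inject.

Let $\Pi$ be the product of copies $V_{ij}$ of $V$, where
$1\leqslant i<j\leqslant k$. For $e\in E$ let $\iota_i(e)\in\Pi$ have
component $e^-$ in $V_{ij}$ for $j>i$, component $e^+$ in $V_{ji}$ for
$j<i$, and trivial components elsewhere. For $i<j$ the maps $\iota_i$
and $\iota_j$ extend to a homomorphism $V\to\Pi$. Its component in
$V_{ij}$ is the identity, and its other components factor through $r$
and take values in $E^-$ or $E^+$. It sends $\rho$ to the element
$\rho_{ij}\in V_{ij}$.

Let $Q$ be the quotient of $\Pi$ in which all the central elements
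$\rho_{ij}$ are identified with one element $\bar\rho$ of order $p$.
Send $e_\ell$ to $\iota_i(e)$, where $i$ is the type of $\ell$, and map
$\Delta$ to $Q$ by $A\mapsto1$, $\zeta\mapsto\bar\rho$. This respects
(R1)--(R3). Since $E^\pm$ meet $\langle\rho\rangle$ trivially, the
resulting maps from $\Delta_z$, $E\times\Delta_z$, and $V$ to $Q$ are
injective.
\end{proof}

\begin{ML1}
Suppose that the girth of $V$ is at least $2\pi/\theta$. Then $G$ acts
properly and co-compactly on a piecewise Euclidean Hadamard space $X$
of dimension $d$, and a subgroup of finite index acts freely. There is
a $\Delta$-equivariant isometric embedding $f:\R^d\to X$ such that the
stabiliser of $f(z)$ is $G_z$. Moreover,
\begin{itemize}
\item[(a)] the fixed point set of $E_\ell$ meets $f(\R^d)$ exactly in
  $f(\ell)$;
\item[(b)] if $z$ is a crossing, then $f(z)$ is the only fixed point of
  $G_z$.
\end{itemize}
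If also $\varepsilon(V)<1/(k-1)$, then $G$ has property~{\rm(T)}.
\end{ML1}
\begin{proof}
We use a variant of the basic construction for complexes of groups;
compare~\cite[II.12]{BH}. Let $X$ be the quotient of $G\times\R^d$ by
the equivalence relation
$$
(g,z)\sim(g',z')\quad\text{if}\quad z'=\delta z\ \text{ and }\
g'\delta\in gG_z\ \text{ for some }\delta\in\Delta,
$$
and set $f(z)=[1,z]$. The group $G$ acts on the first factor. The map
$f$ is $\Delta$-equivariant, and the stabiliser of $f(z)$ is $G_z$. The
space $X$ is connected, since every generator of $G$ takes $f(\R^d)$ to
a set which meets it.

There is a locally finite $\Delta$-invariant family of hyperplanes
which cuts $\R^d$ into compact cells and is such that every member of
$\HH$ is an intersection of some of them. Take the barycentric
subdivision of these cells. No simplex contains two distinct points of
one $\Delta$-orbit, and $G_z$ is constant on each open simplex. This
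makes $X$ a locally finite Euclidean polyhedral complex on which $G$
acts properly and co-compactly. The kernel of the homomorphism in
Lemma~\ref{local} acts freely.

\smallskip
{\it Links.} Let $S$ be the unit sphere in $\R^d$. For $\ell\ni z$ let
$S_\ell\subset S$ be the sphere of directions of $\ell$. Near $z$ there
are no other centres or crossings. Hence the link $L$ of $f(z)$ is the
quotient of $G_z\times S$ by the identifications
$$
(g\sigma,\xi)\sim(g,\sigma\xi)\quad(\sigma\in\Delta_z),\qquad
(ge,\xi)\sim(g,\xi)\quad(e\in E_\ell,\ \xi\in S_\ell).
$$
By Lemma~\ref{local} the subgroup $\Delta_z$ is central in $G_z$ and
meets each $E_\ell$ with $\ell\ni z$ trivially. Thus $L$ consists of
embedded copies of $S$, indexed by $G_z/\Delta_z$, which are glued
isometrically along copies of the $S_\ell$, indexed by
$G_z/E_\ell\Delta_z$.

If $z$ lies on at most one member of $\HH$, then the cone over $L$
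consists of Euclidean spaces glued along one subspace. It is CAT(0) by
Reshetnyak's gluing theorem~\cite[II.11.1]{BH}, and each of these
Euclidean spaces is convex in it. So $L$ is CAT(1) by Berestovskii's
theorem~\cite[II.3.14]{BH}.

Now let $z=\ell\cap m$. The copies of $S$ correspond to the edges of
the coset graph $\Lambda$ of $G_z/\Delta_z$, and the copies of $S_\ell$
and $S_m$ to its vertices. This graph is the coset graph of
$V/\langle\rho\rangle$ or a covering of it. Give its edges length
$\theta$; then every essential loop has length at least $2\pi$. The
function
$$
\xi\longmapsto\min\{\theta,\,d(\xi,S_\ell)\}
$$
on $S$ is $\Delta_z$-invariant, vanishes on $S_\ell$, and equals
$\theta$ on $S_m$. It therefore defines a $1$-Lipschitz map
$L\to\Lambda$. Let $\tilde L\to L$ be the pull-back of the universal
covering of $\Lambda$. Every loop in $L$ of length less than $2\pi$
lifts to a loop in $\tilde L$.

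The cone over $\tilde L$ consists of Euclidean spaces glued along
subspaces in the pattern of a tree. As before, $\tilde L$ is CAT(1),
and each copy of $S$ is isometrically embedded in it. A geodesic
triangle in $L$ of perimeter less than $2\pi$ lifts to a geodesic
triangle in $\tilde L$, and the projection does not increase distances.
Hence $L$ is CAT(1). Also, antipodal points of a copy of $S$ are at
distance $\pi$ in $L$. Indeed, a shorter path together with a half of a
great circle would lift to a loop in $\tilde L$.

By the link condition~\cite[II.5.2]{BH} the space $X$ is locally
CAT(0). The statement on antipodal points shows that $f$ takes straight
lines to local geodesics.

\smallskip
{\it Simple connectivity.} Let $\tilde X$ be the universal cover of
$X$, and lift $f$ to a map $\tilde f:\R^d\to\tilde X$. Each
$\delta\in\Delta$ has a unique lift $\tilde\delta$ to $\tilde X$ with
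$\tilde\delta\circ\tilde f=\tilde f\circ\delta$. Since $\ell$ is
connected, each element of $E_\ell$ has a unique lift which fixes
$\tilde f(\ell)$ point-wise. By uniqueness, these lifts define actions
of $\Delta$ and of the $E_\ell$ which satisfy~(R1). The relations (R2)
and (R3) at a crossing $z$ involve only lifts fixing $\tilde f(z)$, and
a lift of the identity with a fixed point is trivial. So they hold as
well, and the action of $G$ lifts to $\tilde X$.

The formula $[g,z]\mapsto g\cdot\tilde f(z)$ now defines a continuous
section of the covering. Thus $X$ is simply connected. By the
Cartan--Hadamard theorem~\cite[II.4.1]{BH} it is an Hadamard space.
Local geodesics in it are geodesics, so $f$ is an isometric embedding.

\smallskip
{\it Fixed point sets.} Suppose that $E_\ell$ fixes $f(z)$, where
$z\notin\ell$. By convexity it fixes the image of the convex hull of
$\ell$ and $z$. This hull has dimension $d/2+1$, so it contains a point
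$z'$ which is not a centre and lies on no member of $\HH$. Then
$G_{z'}$ is trivial, a contradiction. This proves~(a).

If $z=\ell\cap m$, then the stabiliser in $G_z$ of a direction at
$f(z)$ is trivial or conjugate to $E_\ell$ or $E_m$. So $G_z$ fixes no
direction, and convexity gives~(b).

\smallskip
{\it Property~{\rm(T)}.} By~(R3) the subgroup generated by
$E_{\ell_1},\dots,E_{\ell_k}$ contains the stabilisers in $\Delta$ of
the points $\ell_i\cap\ell_j$. By admissibility it contains $\Delta$,
and by~(R1) it is the whole group $G$. Any two of these $k$ subgroups
generate a copy of $V$, and Prop.~\ref{T} applies.
\end{proof}

We turn to automorphisms. The group $\Delta$ acts faithfully on $\HH$,
since the crossings affinely span $\R^d$, and we regard it as a group
of permutations of $\HH$. A {\it symmetry} of $\HH$ is a type-preserving
permutation $\tau$ which normalises $\Delta$ and is such that
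$\tau\delta\tau^{-1}$ and $\delta$ have the same linear part for every
$\delta\in\Delta$. A symmetry need not be induced by a homeomorphism of
$\R^d$.

\begin{ML2}
Suppose that the girth of $V$ is at least $2\pi/\theta$ and that
$\varepsilon(V)<1/(k-1)$. Let $\Phi$ be a torsion-free group of
symmetries of $\HH$ which fixes two members of different types. Then
for every subgroup $K\leqslant G$ of finite index a subgroup of finite
index in $\Phi$ embeds in $\Out(K)$.
\end{ML2}
\begin{proof}
For a symmetry $\tau$ set
$$
\varphi_\tau(\delta)=\tau\delta\tau^{-1},\qquad
\varphi_\tau(e_\ell)=e_{\tau\ell}.
$$
This respects (R1). It respects (R2), because that relation is imposed
on all pairs of members of different types. A crossing $\ell\cap m$ is
a centre if and only if an element of $\Delta$ with linear part $\zeta$
preserves both $\ell$ and $m$, and this element is then
$\sigma_{\ell\cap m}$. In that case $\tau\ell\cap\tau m$ is a centre
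too, and
$\tau\sigma_{\ell\cap m}\tau^{-1}=\sigma_{\tau\ell\cap\tau m}$. So (R3)
is respected as well, and $\tau\mapsto\varphi_\tau$ is a homomorphism
from $\Phi$ to $\Aut(G)$. By statement~(a) of Main Lemma~I the subgroup
$E_\ell$ determines $\ell$. Hence this homomorphism is injective.

Let $z$ be the crossing of the two members fixed by $\Phi$. Then every
$\varphi_\tau$, where $\tau\in\Phi$, is the identity on $G_z$. If it is
the conjugation by $g\in G$, then $g$ centralises $G_z$ and so preserves
its moduli space. By statement~(b) this moduli space is the single
point $f(z)$, and therefore $g$ lies in the finite group $G_z$. Thus
$\tau$ has finite order and is trivial. Now Lemma~\ref{restrict}
applies.
\end{proof}

\section{Proofs of the theorems}
\label{proofs}
\begin{proof}[Proof of Theorem~\ref{t1}]
Take $d=p=2$, $\zeta=-1$, and $A=2\Z^2$. The set of centres is $\Z^2$.
In coordinates $(x,y)$ consider the four lines
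$$
\ell_1:\ x=0,\qquad \ell_2:\ y=0,\qquad
\ell_3:\ x+y=1,\qquad \ell_4:\ x-y=\tfrac12.
$$
Here $k=4$ and $\theta=\pi/4$. The $\Delta$-orbits of the lines are
given by
$$
x\in2\Z,\qquad y\in2\Z,\qquad x+y\in1+2\Z,\qquad
x-y\in\pm\tfrac12+2\Z.
$$
Lines of the first three types cross at integer points, and by parity
no three of them are concurrent. Lines of the fourth type contain no
integer points. The group $\Delta$ is generated by the point
reflections in $(0,0)$, $(0,1)$, and $(1,0)$, which are the crossings of
$\ell_1$, $\ell_2$, and $\ell_3$. Thus the arrangement is admissible.

The block of Lemma~\ref{block1} has girth at least $8=2\pi/\theta$, and
$\varepsilon(V)<1/3$. By Main Lemma~I the group $G$ has property~(T)
and has a subgroup $K$ of finite index which acts freely and
co-compactly on a two-dimensional Hadamard space $X$. The required
complex is $X/K$.

Write $m_c$ for the line $x-y=c$. Let $\tau$ fix all lines of the first
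three types, and set
$$
\tau(m_c)=
\begin{cases}
m_{c+2},& c\in\frac12+2\Z,\\
m_{c-2},& c\in-\frac12+2\Z.
\end{cases}
$$
The elements of $\Delta$ act on the parameter by $c\mapsto\pm c+2j$,
where $j\in\Z$. Hence $\tau$ commutes with $\Delta$ and is a symmetry.
It has infinite order and fixes $\ell_1$ and $\ell_2$. Main Lemma~II,
applied to $\Phi=\langle\tau\rangle$, finishes the proof.
\end{proof}

\begin{remark*}
The images under $\varphi_\tau^j$ of the three finite groups generated
by pairs from $E_{\ell_1}$, $E_{\ell_2}$, $E_{\ell_4}$ have as moduli
spaces the points
$$
f(0,0),\qquad f(\tfrac12+2j,0),\qquad f(0,-\tfrac12-2j).
$$
They span a flat triangle of size comparable with $j$. This triangle
survives the rescaling used in Paulin's argument, which explains why
the limit is not a tree.
\end{remark*}

\begin{proof}[Proof of Theorem~\ref{t2}]
Consider the lines in $\R^2$ of slopes $0,1,\dots,n$, and $\infty$, and
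let $\theta$ be the smallest angle between two of them. By
Lemma~\ref{block2} there are an odd prime $p>n$ and a $p$-block $V$ of
girth at least $2\pi/\theta$ with $\varepsilon(V)<1/(n+1)$.

Let $\zeta$ be a primitive $p$th root of unity, and let $M=\Z[\zeta]^n$
with the standard basis $b_1,\dots,b_n$. Choose a $\zeta$-invariant
inner product on $M_\R=M\otimes\R$. We work in the orthogonal sum
$M_\R\oplus M_\R$, with coordinates $(x,y)$, on which $\zeta$ acts by
multiplication. Consider the $k=n+2$ subspaces
$$
\ell_0:\ y=0,\qquad \ell_i:\ y=i(x-b_i)\quad(1\leqslant i\leqslant n),
\qquad \ell_\infty:\ x=0.
$$
Their directions are the tensor products of the lines above with
$M_\R$. So they are pairwise complementary, and the smallest angle
between them is $\theta$.

Let $\Omega$ be the $\Z[\zeta]$-module generated by the vectors
$(b_i,0)$ and $(0,ib_i)$. Set $A=(1-\zeta)\Omega$ and
$\Delta=A\rtimes\langle\zeta\rangle$. The points
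\begin{equation}
\label{points}
\ell_0\cap\ell_\infty=(0,0),\qquad \ell_0\cap\ell_i=(b_i,0),\qquad
\ell_\infty\cap\ell_i=(0,-ib_i)
\end{equation}
lie in $\Omega$ and are therefore centres. Since
$\sigma_z\sigma_0^{-1}$ is the translation by $(1-\zeta)z$, the
rotations about these points generate $\Delta$. This verifies
condition~(ii).

Each of the $k$ subspaces passes through a centre, so its
$\Delta$-orbit coincides with its $A$-orbit. Thus members of one type
are given by equations whose constant terms lie in $M$ and agree modulo
$1-\zeta$. The differences of the finite slopes divide $n!$, which is
prime to $p$. Hence every crossing has coordinates in $M[1/n!]$, and its
reduction modulo $1-\zeta$, a point of $\F_p^n\oplus\F_p^n$, depends on
the two types only. These reductions are those of the
points~\eqref{points} and, for $1\leqslant i<j\leqslant n$, of a point
with
$$
x=(ib_i-jb_j)/(i-j).
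$$
They are all distinct. So no point lies on three members, and the
arrangement is admissible. Main Lemma~I gives a Kazhdan group $G$ with
a subgroup $K$ of finite index such that $X/K$ is a finite
non-positively curved complex with fundamental group $K$.

Let $\Phi$ be the group of matrices $g\in\GL_n(\Z)$ congruent to the
identity modulo $p\cdot n!$. It has finite index and is torsion-free by
Minkowski's lemma. It acts on $M_\R\oplus M_\R$ by
$(x,y)\mapsto(gx,gy)$. This action commutes with $\zeta$ and preserves
$\Omega$, so it normalises $\Delta$ and preserves linear parts. It
fixes $\ell_0$ and $\ell_\infty$, and it takes $\ell_i$ to its
translate by
$$
((g-1)b_i,0)\in p\,\Omega\subset A.
$$
Hence $\Phi$ acts on $\HH$ by symmetries. This action is faithful,
since the induced action on $A$ is faithful. Main Lemma~II now gives
the statement.
\end{proof}

\end{document}
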